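\documentclass[12pt, reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Laurent}{\FF_2(\!(T)\!)}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Kac--Moody Buildings in Mixed Characteristic}
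\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{Keywords: Strongly transitive buildings, BN-pairs, Groups of Kac--Moody type, Local fields}
\thanks{Mathematics Subject Classification 2020: 20E42, 22D05, 51E24}

\begin{abstract}
We construct topologically simple locally compact groups with a BN-pair of simply laced indefinite type whose buildings have $2$-adic Bruhat--Tits buildings as residues. More generally, we classify the strongly transitive buildings with three chambers per panel, for all diagrams with labels in $\{3,4,\infty\}$ and no subdiagram of type $(3,3,4)$. They are parametrized by one local field with residue field $\FF_2$ for each affine triangle of the diagram and three elements of $\FF_2$ for each compact hyperbolic triangle. For each diagram, exactly one of these buildings admits a twinning.
\end{abstract}

\maketitle

\section{Introduction}

A building is \emph{strongly transitive} if its group of type-preserving automorphisms is transitive on the pairs formed by an apartment and one of its chambers. If such a building is thick and locally finite, then this group is locally compact and has a BN-pair. In affine type, Bruhat--Tits theory provides examples of two kinds. The building of $\mathrm{SL}_3(\FF_p(\!(T)\!))$ is one half of a twin building, whereas the building of $\mathrm{SL}_3(\QQ_p)$ is not. Kac--Moody groups over finite fields extend the first kind to indefinite types (cf.\ \cite{Ti87}, \cite{Ti92}, \cite{RR06}). This raises two questions. Does the second kind also extend to irreducible $2$-spherical indefinite types? And can the strongly transitive buildings of such a type be classified?

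Over $\FF_2$, Bischof has found a large supply of exotic groups of Kac--Moody type. His commutator blueprints \cite{BiConstruction} give uncountably many RGD-systems of type $(4,4,4)$ (cf.\ \cite{BiRGD}, \cite{Bi444}). These systems produce new twinnings but no new buildings: by \cite{BCM}, all of them act on the same building. In this paper we construct new buildings, and we answer both questions for a large class of diagrams in the \emph{trivalent} case, where every panel has three chambers.

\subsection*{Buildings of simply laced type}

For a non-archimedean local field $K$ we write $X(K)$ for the Bruhat--Tits building of $\mathrm{SL}_3(K)$. It is trivalent exactly when $K$ has residue field $\FF_2$, that is, when $K$ is $\Laurent$ or a finite totally ramified extension of $\QQ_2$.

\begin{thmintro}\label{thmA}
Let $(W,S)$ have finite rank at least $4$ and suppose $m_{st}=3$ for all $s\neq t\in S$. For each $3$-element subset $\tau\subseteq S$ let $K_\tau$ be a local field with residue field $\FF_2$. Up to isomorphism there is exactly one building of type $(W,S)$ in which, for each $\tau$, all $\tau$-residues are isomorphic to $X(K_\tau)$. It is strongly transitive, and every trivalent strongly transitive building of type $(W,S)$ is of this form.
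\end{thmintro}

\begin{rkintro}
No compatibility between the fields is required. For instance, $X(\QQ_2)$, $X(\QQ_2(\sqrt2))$ and $X(\Laurent)$ can occur in one building. In rank $4$ the Weyl group is the reflection group of the regular ideal hyperbolic tetrahedron. Trivalent twin buildings of these types satisfy the local-to-global theorem of M\"uhlherr and Ronan \cite{MR95}. So the phenomenon is different from the one behind the exotic twinnings in \cite{Bi444}.
\end{rkintro}

\subsection*{The classification}

We call $(W,S)$ \emph{admissible} if it has finite rank at least $3$, if $m_{st}\in\{3,4,\infty\}$ for all $s\neq t$, and if no triple in $S$ has type $(3,3,4)$. A triple is \emph{affine} if it has type $(3,3,3)$, and \emph{hyperbolic} if it has type $(3,4,4)$ or $(4,4,4)$.

Let $\tau$ be a hyperbolic triple and $s\in\tau$. In Definition~\ref{def:curv} we attach to each residue $R$ of type $\tau\setminus\{s\}$ in a trivalent building a \emph{curvature} $\kappa_s(R)\in\FF_2$. A \emph{local datum} consists of
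\begin{itemize}
\item a local field $K_\tau$ with residue field $\FF_2$, up to isomorphism, for each affine triple $\tau$;
\item an element $\kappa_{\tau,s}\in\FF_2$ for each hyperbolic triple $\tau$ and each $s\in\tau$.
\end{itemize}
A trivalent building \emph{realizes} this datum if its residues of affine type $\tau$ are all isomorphic to $X(K_\tau)$, and if $\kappa_s(R)=\kappa_{\tau,s}$ whenever $\tau$ is hyperbolic and $R$ has type $\tau\setminus\{s\}$.

\begin{thmintro}\label{thmB}
Let $(W,S)$ be admissible. A trivalent building of type $(W,S)$ is strongly transitive if and only if it realizes a local datum. This gives a bijection between the local data and the isomorphism classes of trivalent strongly transitive buildings of type $(W,S)$.
\end{thmintro}

Theorem~\ref{thmA} is a special case. The next result locates Kac--Moody theory within the classification.

\begin{thmintro}\label{thmC}
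A trivalent building of admissible type is one half of a twin building if and only if it realizes the local datum in which every $K_\tau$ is $\Laurent$ and every $\kappa_{\tau,s}$ is $0$.
\end{thmintro}

Thus there are exactly eight trivalent strongly transitive buildings of type $(4,4,4)$, and seven of them come from no RGD-system. Every building in Theorem~\ref{thmB} yields a simple group.

\begin{thmintro}\label{thmD}
Let $\Delta$ be a trivalent strongly transitive building of admissible type. Then $\Aut(\Delta)$ has a smallest non-trivial closed normal subgroup $M$. This group is non-discrete, compactly generated and topologically simple, and it acts strongly transitively on $\Delta$. The stabilizer in $M$ of a residue of affine type $\tau$ induces on it a group containing $\mathrm{PSL}_3(K_\tau)$. The topological group $M$ determines $\Delta$ up to a permutation of $S$.
\end{thmintro}

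In particular, each diagram in Theorem~\ref{thmA} is the type of a BN-pair in infinitely many pairwise non-isomorphic simple locally compact groups, all with the same spherical residues.

\begin{rkintro}
Building outwards from a chamber is a method of Ronan \cite{Ro86}; in general it gives no control over automorphisms. Local invariants that restore such control are known for $2$-dimensional polygonal complexes. Haglund \cite{Ha02} used holonomy to obtain homogeneous hyperbolic buildings, and \'Swi\k{a}tkowski \cite{Sw98} classified highly symmetric trivalent polygonal complexes by $\FF_2$-valued invariants. Our curvature is an invariant of this kind, and the rank $3$ hyperbolic case of Theorem~\ref{thmB} should be regarded as a variant of \'Swi\k{a}tkowski's work. Two vertex-transitive trivalent buildings of type $(4,4,4)$ also appear in \cite{CKV12}. The main new point here is the passage to arbitrary rank, where infinite and overlapping affine residues are prescribed and strong transitivity is retained.
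\end{rkintro}

\begin{rkintro}
Our proofs use that panels have three chambers, and they do not cover the labels $2$ and $6$ or the type $(3,3,4)$. We do not decide whether there are analogues of Theorem~\ref{thmA} in odd residue characteristic.
\end{rkintro}

\subsection*{Overview}

In Section~\ref{sec:prelim} we cover $W$ by cosets of spherical and affine type and determine how they overlap. In Section~\ref{sec:residues} we show that isomorphisms extend from these overlaps. For polygons there is a parity condition, which leads to the curvature. For $X(K)$ there is no condition, whatever $K$ is, and this is why the fields can be chosen freely. Theorem~\ref{thmB} is proved in Section~\ref{sec:class}, and Theorems~\ref{thmC} and~\ref{thmD} in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}
Throughout, $(W,S)$ is admissible. Buildings are trivalent and carry their complete system of apartments, and isomorphisms preserve types. Our reference for standard facts is \cite{AB08}.
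\end{convention}

\subsection*{Coxeter systems}

Let $\ell$ be the length function and put $W_I:=\langle I\rangle$ for $I\subseteq S$. We say that $w$ \emph{ends in} $v$ if $\ell(wv^{-1})=\ell(w)-\ell(v)$, and we let $D(w)$ be the set of all $s\in S$ in which $w$ ends. If $s\neq t\in D(w)$, then $m_{st}<\infty$ and $w$ ends in the longest element $r_{\{s,t\}}$ of $W_{\{s,t\}}$. An \emph{ideal} is a non-empty set $\Omega\subseteq W$ such that $ws\in\Omega$ for all $w\in\Omega$ and $s\in D(w)$. Whenever we write a coset as $gW_I$, it is understood that $g$ is its shortest element. We call $\ell(g)$ the \emph{level} of the coset.

For finite labels, the first part of the next lemma can also be found in \cite[Section~2]{BiConstruction}.

\begin{lemma}\label{lem:ends}
\begin{enumerate}[label=(\alph*)]
\item If $a,t,u\in S$ are pairwise distinct, then no element of $W$ ends both in $at$ and in $u$. In particular, $|D(w)|\leq2$ for all $w\in W$.
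\item If $gW_I$ is a coset and $v\in W_I$ has length at least $2$, then $D(gv)=D(v)\subseteq I$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the canonical linear representation, with $(e_s,e_t)=-\cos(\pi/m_{st})$. An element $w$ ending in $at$ and in $u$ maps the positive roots $\beta:=te_a$ and $e_u$ to negative roots. We have
\[ (\beta,e_u)=(e_a,e_u)+2\cos(\pi/m_{at})(e_t,e_u)\leq-1. \]
So the two reflections generate an infinite dihedral group, and infinitely many roots are non-negative combinations of $\beta$ and $e_u$. All of them are made negative by $w$, which is impossible. This proves (a), and (b) follows.
\end{proof}

For $g\in W$ we put $E(g):=\{t\in S\setminus D(g)\mid |D(gt)|=2\}$.

\begin{lemma}\label{lem:E}
If $t\in E(g)$ and $D(gt)=\{t,u\}$, then $g$ ends in $tu$. We have $|E(g)|\leq2$. If $s\neq t\in E(g)$, then $\{s,t,u\}$ is affine for some $u\in D(g)$.
\end{lemma}
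\begin{proof}
As $gt$ ends in $r_{\{t,u\}}$, the element $g$ ends in $tu$, and even in $utu$ if $m_{tu}=4$. By Lemma~\ref{lem:ends}(a) we have $D(g)=\{u\}$, so $u$ does not depend on $t\in E(g)$. Hence $E(g)\subseteq D(gu)$ and $|E(g)|\leq2$. Let $s\neq t\in E(g)$. Then $m_{st}<\infty$. If $m_{tu}=4$, then $gu$ ends in $ut$ and in $s$, which is impossible. Thus $m_{tu}=3$, and likewise $m_{su}=3$. Admissibility gives $m_{st}=3$.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $C=gW_I$ and $C'=g'W_{I'}$ be cosets which meet, with $\ell(g')\leq\ell(g)$. Put $J:=I\cap I'$. Then one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $C\cap C'=gW_J$;
\item $\ell(g')=\ell(g)$ and $C\cap C'=gtW_J$, where $D(gt)=\{t,u\}$ with $t\in I\setminus I'$ and $u\in I'\setminus I$. In particular, $t\in E(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The intersection is a coset $hW_J$. Write $h=gv=g'v'$ with $v\in W_I$ and $v'\in W_{I'}$. Then $\ell(v')\geq\ell(v)$. Suppose $v\neq1$, and choose $t\in D(v)$ and $u\in D(v')$. Both lie in $D(h)$, so neither lies in $J$. In particular $D(h)\not\subseteq I'$, and Lemma~\ref{lem:ends}(b) gives $\ell(v')=1$. Thus $v=t$ and $v'=u$.
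\end{proof}

\subsection*{Pieces and junctions}

\begin{definition}
\begin{enumerate}[label=(\alph*)]
\item A \emph{piece} is a coset $gW_I$, where $I$ is a singleton, a pair $\{s,t\}$ with $m_{st}<\infty$, or an affine triple. In the last two cases it is called \emph{polygonal} and \emph{affine}, respectively. We let $\Omega_n$ be the union of $\{1\}$ and all pieces of level less than $n$.
\item A polygonal piece is \emph{free} if it lies in no affine piece of smaller level.
\item A \emph{junction of level $n$} is a pair $(w,s)\in W\times S$ such that $\ell(w)=n+1$, $D(w)=\{t,u\}$ and $\{s,t,u\}$ is a hyperbolic triple. Its \emph{wings} are the pieces of type $\{s,t\}$ and $\{s,u\}$ containing $w$.
\end{enumerate}
\end{definition}

There are finitely many pieces of each level. The set $\Omega_n$ contains all elements of length at most $n$, and it is an ideal by Lemma~\ref{lem:ends}(b). For an affine triple $I$ and a proper subset $E\subset I$ we put
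\[ A_E:=\bigcup_{J\subsetneq I}W_J\;\cup\;\bigcup_{t\in E}tW_{I\setminus\{t\}}. \]

\begin{lemma}\label{lem:pieces}
\begin{enumerate}[label=(\alph*)]
\item Let $(w,s)$ be a junction of level $n$. Then its wings are free of level $n$, and $D(ws)=\{s\}$.
\item Let $C=gW_{\{s,t\}}$ be free of level $n$. Then $\{s,t\}\not\subseteq E(g)$, and $C$ is a wing of at most one junction.
\item Let $C$ be as in (b). Let $C'\neq C$ be a piece of level at most $n$ which is not an affine piece of level $n$. If $x\in C\cap C'$ and $\ell(x)\geq n+2$, then $C$ and $C'$ are the wings of a junction $(w,s')$, and $x=ws'$.
\item Let $C=gW_I$ be affine of level $n$ and let $C'\neq C$ be a piece of level at most $n$. Then either $C\cap C'\subseteq gA_\emptyset$, or $C'$ is affine and $C\cap C'=gtW_{I\setminus\{t\}}$ with $t\in E(g)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $D(w)=\{t,u\}$. By Lemma~\ref{lem:ends}(b) we have $D(wt)=\{u\}$. So $wt$ is the shortest element of the wing of type $\{s,t\}$. An affine piece of smaller level containing this wing would have type $\{s,t,u\}$, but this triple is hyperbolic. Finally, $D(ws)=D(ts)=\{s\}$ by Lemma~\ref{lem:ends}(b).

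(b) If $s,t\in E(g)$, then Lemma~\ref{lem:E} gives an affine piece of smaller level containing $C$. A junction with wing $C$ is either $(gt,s)$ with $t\in E(g)$, or $(gs,t)$ with $s\in E(g)$.

(c) In case (i) of Lemma~\ref{lem:overlap} we would have $C\subset C'$, which is excluded. So we are in case (ii), and $C'$ has level $n$ and is not affine. After possibly interchanging $s$ and $t$, we have $x=gts$ and $D(gt)=\{t,u\}$, and $C'$ has type $\{s,u\}$. All labels of $\{s,t,u\}$ are finite. This triple is not affine, because $u\in D(g)$ and $C$ is free. Thus $(gt,s)$ is a junction.

(d) This follows from Lemma~\ref{lem:overlap}, since $tW_J\subseteq A_\emptyset$ if $|J|\leq1$.
\end{proof}

\subsection*{Partial buildings}

\begin{definition}
Let $\Omega$ be an ideal. A \emph{system} $Y$ over $\Omega$ consists of sets $Y_w$ $(w\in\Omega)$ with $|Y_1|=1$, and of surjective two-to-one maps $\pi_s\colon Y_w\to Y_{ws}$ for $s\in D(w)$. If $D(w)=\{s,t\}$, we require that the two composites $Y_w\to Y_{wr_{\{s,t\}}}$ agree. The elements of $Y_w$ are the \emph{chambers above $w$}; they have \emph{length} $\ell(w)$. An isomorphism of systems is a family of bijections commuting with the maps $\pi_s$.
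\end{definition}

A building $\Delta$ with a base chamber $c$ is a system over $W$. Here $Y_w=\{x\mid\delta(c,x)=w\}$, and $\pi_s(x)$ is the projection of $c$ onto the $s$-panel of $x$. Isomorphisms of pointed buildings are the same as isomorphisms of these systems. An apartment through $c$ has exactly one chamber above each $w$, and it is closed under the maps $\pi_s$.

Let $Y$ be a system over $\Omega$ and let $gW_I$ be a coset with $g\in\Omega$. Reduced expressions are connected by braid moves, so there is a well-defined map $Y_{gv}\to Y_g$ for each $v\in A:=g^{-1}\Omega\cap W_I$. The preimages of $y\in Y_g$ form a system $R_I(y)$ over $A$ with base chamber $y$. We call it a \emph{residue above} $gW_I$. For buildings these are the usual residues.

\begin{lemma}\label{lem:glue}
In this situation suppose $I\subseteq A$. Then $\Omega':=\Omega\cup gW_I$ is an ideal, and the following hold:
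\begin{enumerate}[label=(\alph*)]
\item Let $X$ be a system over $W_I$, and let an isomorphism $X|_A\to R_I(y)$ be given for each $y\in Y_g$. Attaching a copy of $X$ along each of them extends $Y$ to a system over $\Omega'$.
\item Let $\phi$ be an isomorphism between the restrictions to $\Omega$ of two systems over $\Omega'$. Any extensions of $\phi$ to the individual residues above $gW_I$ combine to an isomorphism over $\Omega'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:ends}(b), each $w\in\Omega'\setminus\Omega$ satisfies $D(w)\subseteq I$. So every new map $\pi_s$, and every new condition on these maps, lies within a single residue above $gW_I$.
\end{proof}

If $w\notin\Omega$, $D(w)=\{s\}$ and $ws\in\Omega$, then we can \emph{adjoin} $w$ by putting $Y_w:=Y_{ws}\times\FF_2$. Isomorphisms extend over such an element by arbitrary bijections between the fibres of $\pi_s$.

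\section{Residues of rank two and three}\label{sec:residues}

\subsection*{Polygons}

By a \emph{polygon} we mean a trivalent generalized $m$-gon with $m\in\{3,4\}$. For $m=3$ it is the Fano plane. For $m=4$ it is the quadrangle whose points are the $2$-subsets of $\{1,\ldots,6\}$ and whose lines are the partitions into three such subsets (cf.\ \cite[5.2.3]{PT84}). Both are self-dual and Moufang. The stabilizer $U$ of a chamber has order $2^m$ and acts regularly on the apartments through that chamber. It is generated by the root elations $u_1,\ldots,u_m$, and the only non-trivial commutation relation between them is $[u_1,u_m]=u_2\cdots u_{m-1}$.

An \emph{$s$-transversal} of a set $P$ of chambers is a map $y$ assigning to each $x\in P$ a chamber $y(x)\neq x$ in the $s$-panel of $x$.

\begin{definition}
Let $P$ be a $t$-panel in a polygon of type $\{s,t\}$, and let $y$ be an $s$-transversal of $P$. We regard $t$-panels as lines and $s$-panels as points. Then $y$ determines three lines other than $P$, one through each point of $P$. We put $\epsilon(P,y):=0$ if these lines pass through a common point (for $m=3$), or all meet a common line other than $P$ (for $m=4$). Otherwise we put $\epsilon(P,y):=1\in\FF_2$.
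\end{definition}

\begin{lemma}\label{lem:parity}
Changing $y$ at one chamber changes $\epsilon(P,y)$.
\end{lemma}
\begin{proof}
Fix two of the three lines. We show that exactly one choice of the third gives $\epsilon=0$. In the plane it is the line through the intersection point of the first two. In the quadrangle we may assume that $P=12|34|56$ and that the two lines are $12|35|46$ and $34|15|26$. The other lines meeting both are $14|26|35$ and $15|23|46$. Each of these meets $56|14|23$, and neither meets $56|13|24$.
\end{proof}

\begin{lemma}\label{lem:polygon}
Let $R,R'$ be pointed polygons of type $\{s,t\}$ and let $\phi\colon R|_A\to R'|_A$ be an isomorphism. Suppose that $A=\{1,s,t\}$, or that $A=\{1,s,t,ts\}$ and $\phi$ preserves $\epsilon$ on the $t$-panel of the base chamber. Then $\phi$ extends to an isomorphism $R\to R'$. If $\Sigma,\Sigma'$ are apartments through the base chambers and $\phi(\Sigma|_A)\subseteq\Sigma'$, then the extension can be chosen to map $\Sigma$ to $\Sigma'$.
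\end{lemma}
\begin{proof}
For any $\Sigma$, the set $\phi(\Sigma|_A)$ is a minimal gallery and so lies in an apartment $\Sigma'$. Let $\psi\colon R\to R'$ be the pointed isomorphism mapping $\Sigma$ to $\Sigma'$. It agrees with $\phi$ on each panel having two chambers in $\Sigma|_A$. This settles the first case. In the second case one $s$-panel remains. There the two maps agree by Lemma~\ref{lem:parity}, since both preserve $\epsilon$.
\end{proof}

The \emph{top chambers} of a pointed polygon are those opposite to the base chamber. Its \emph{opposition graph} has the top chambers as edges, and the panels containing top chambers as vertices. Every vertex has degree $2$, so this graph is a disjoint union of cycles.

\begin{lemma}\label{lem:opp}
Let $R$ be a pointed polygon of type $\{s,t\}$.
\begin{enumerate}[label=(\alph*)]
\item If $m_{st}=3$, then the opposition graph is a single cycle.
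\item If $m_{st}=4$, then it consists of two cycles. The $s$-panels of two distinct $t$-adjacent chambers above $tst$ lie on different cycles.
\item If $m_{st}=4$, then some automorphism of $R$ fixes all chambers above $\{1,s,t,st\}$ and moves all chambers above $ts$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an apartment $(\sigma_v)_v$ through the base chamber, and number the elations along its gallery of type $(t,s,\ldots)$. The group $U$ is transitive on the chambers above each $v$ and regular on the top chambers. The cycles correspond to the cosets of $\langle u_1,u_m\rangle$. For $m=3$ this subgroup is $U$. For $m=4$ it has index $2$ and does not contain $u_3$. So $u_3$ interchanges the two cycles. It also fixes $\sigma_{ts}$ and moves $\sigma_{tst}$, which proves (b). The central element $u_2$ fixes $\sigma_1,\sigma_s,\sigma_t,\sigma_{st}$ and moves $\sigma_{ts}$, which proves (c).
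\end{proof}

\subsection*{Hyperbolic residues}

\begin{definition}\label{def:curv}
Let $\{s,t,u\}$ be a hyperbolic triple, let $R$ be a $\{t,u\}$-residue of a building, and let $y$ be an $s$-transversal of $R$. The \emph{curvature} of $R$ in the direction $s$ is
\[ \kappa_s(R):=\sum_{P}\epsilon(P,y)\in\FF_2. \]
The sum is over all panels $P$ of $R$, and $\epsilon(P,y)$ is computed in the residue of type $\{s,t\}$ or $\{s,u\}$ containing $P$.
\end{definition}

Every chamber of $R$ lies in two of these panels. Hence $\kappa_s(R)$ does not depend on $y$, by Lemma~\ref{lem:parity}. The definition makes sense in any system in which $R$ and the residues just mentioned are complete polygons.

\subsection*{Affine residues}

\begin{lemma}\label{lem:affine}
Let $K$ be a local field with residue field $\FF_2$. Let $X,X'$ be pointed copies of $X(K)$ of type $I$, and let $E\subset I$ with $|E|\leq2$. Then every isomorphism $\phi\colon X|_{A_E}\to X'|_{A_E}$ extends to an isomorphism $X\to X'$. If $\Sigma,\Sigma'$ are apartments through the base chambers and $\phi(\Sigma|_{A_E})\subseteq\Sigma'$, then the extension can be chosen to map $\Sigma$ to $\Sigma'$.
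\end{lemma}
\begin{proof}
Identify $W_I$ with the alcoves of an apartment $\Sigma$ through the base chamber. Let $a_s$ $(s\in I)$ be the simple affine roots, normalized so that their sum is $1$. Then $A_E$ consists of the alcoves on which
\[ -2<a_s<2\quad(s\in E),\qquad -1<a_s<2\quad(s\in I\setminus E). \]
Indeed, $A_\emptyset$ consists of $13$ alcoves, and $tW_{I\setminus\{t\}}$ adds three more. This coset is the hexagon around the vertex at which $a_t=-1$ and the other two roots equal $1$. In particular, $A_E$ is a convex ideal. Therefore $\phi$ is an isometry on $\Sigma|_{A_E}$, and its image lies in an apartment $\Sigma'$ (cf.\ \cite[Theorem~5.73]{AB08}). Since $\mathrm{SL}_3(K)$ is strongly transitive, we may assume that $X'=X$, that $\Sigma'=\Sigma$, and that $\phi$ fixes $\Sigma|_{A_E}$ pointwise. We show that $\phi$ is induced by an automorphism fixing $\Sigma$.

An automorphism of the Fano plane which fixes an apartment pointwise is trivial. So $\phi$ is trivial above $A_\emptyset$. For $t\in E$ there are two planes above $tW_{I\setminus\{t\}}$. One of them, $R_t$, meets $\Sigma$, and $\phi$ is trivial on it. On the other plane $R_t'$, the map $\phi$ fixes both panels of the base chamber pointwise. There is exactly one non-trivial automorphism of $R_t'$ with this property. All of this applies equally to any automorphism of $X$ fixing $\Sigma$. It therefore suffices to find such automorphisms which are non-trivial on $R_t'$ for a prescribed set of $t\in E$, and trivial for the remaining ones.

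Let $\nu$ be the normalized valuation of $K$ and let $\varpi$ be a uniformizer. For $t\in I$ let $\{x_t(\lambda)\mid\lambda\in K\}$ be the root group parametrized so that the fixed points of $x_t(\lambda)$ in $\Sigma$ are given by $a_t\geq-\nu(\lambda)$. Let $\chi_t$ be the corresponding character of the diagonal torus of $\mathrm{PGL}_3(K)$. Then $R_t'=x_t(1)R_t$. The element $x_t(\varpi)$ stabilizes $R_t$ and acts non-trivially on it, because the wall $a_t=-1$ cuts $R_t$. If $h$ is a diagonal element with unit entries, then $h$ fixes $\Sigma$ and $R_t$ pointwise, and
\[ h\,x_t(1)\,z=x_t(1)\,x_t(\chi_t(h)-1)\,z\qquad(z\in R_t). \]
So $h$ is trivial on $R_t'$ if $\chi_t(h)=1$, and non-trivial if $\chi_t(h)=1+\varpi$. Any two of the three characters $\chi_t$ form a basis of the character lattice. As $|E|\leq2$, their values on $h$ can be prescribed independently.
\end{proof}

Every permutation of the three types of $X(K)$ is induced by a simplicial automorphism. So it does not matter how these types are identified with $I$.

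\section{Construction and classification}\label{sec:class}

The \emph{height} of a polygon in a system is the length of its top chambers. If $R$ has height at most $n$, then $R$ and all polygons needed to define $\kappa_s(R)$ lie above pieces of level less than $n$.

\subsection*{Existence}

\begin{theorem}\label{thm:exist}
Every local datum is realized by a building.
\end{theorem}
\begin{proof}
We construct systems over $\Omega_0\subseteq\Omega_1\subseteq\cdots$, each extending the previous one, such that:
\begin{enumerate}[label=(\roman*)]
\item the residues above a polygonal piece of level less than $n$ are polygons, and those above an affine piece of type $\tau$ and level less than $n$ are copies of $X(K_\tau)$;
\item all polygons of height at most $n$ have the prescribed curvatures.
\end{enumerate}
We begin with one chamber. Suppose that the system over $\Omega_n$ is given.

\emph{Step 1.} An element of length $n+1$ outside $\Omega_n$ has a single descent, since otherwise it would lie in a polygonal piece of level less than $n$. We adjoin all these elements. Then we adjoin $ws$ for each junction $(w,s)$ of level $n$. This is possible by Lemma~\ref{lem:pieces}(a) and (c).

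\emph{Step 2.} We treat the free pieces $gW_{\{s,t\}}$ of level $n$ in turn. By Lemma~\ref{lem:pieces}(b) and (c), such a piece meets the current ideal in $g\{1,s,t\}$ if it is not a wing, and in $g\{1,s,t,ts\}$ if it is a wing of the junction $(gt,s)$. Over either of these ideals any two systems are isomorphic. So we can attach polygons by Lemma~\ref{lem:glue}(a). Now the residues above all polygonal pieces of level at most $n$ are polygons, and the curvatures in height $n+1$ are defined.

Suppose that $R$ has height $n+1$ and that $\kappa_s(R)$ has the wrong value. Choose a vertex $P$ of the opposition graph of $R$, say of type $t$. The $\{s,t\}$-polygon $Q$ containing $P$ lies above a wing $gW_{\{s,t\}}$ and was attached along $g\{1,s,t,ts\}$. We compose its attaching map with the transposition of two $s$-adjacent chambers above $gts$. By Lemma~\ref{lem:parity} this changes $\epsilon(P,y)$, and hence $\kappa_s(R)$.

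No other curvature in height at most $n+1$ changes. Indeed, the only panels of $Q$ that could contribute are $P$ and the $s$-panel $P'$ of the base chamber of $Q$. If one of them lies in a polygon of height at most $n+1$, then its chambers of length $n+1$ are top chambers of that polygon. For $P$ this forces the polygon to be $R$. For $P'$ it would give $s\in E(g)$; but $t\in E(g)$, contrary to Lemma~\ref{lem:pieces}(b). So we can correct the curvatures one at a time.

\emph{Step 3.} We treat the affine pieces $gW_\tau$ of level $n$ in turn. By Lemmas~\ref{lem:pieces}(d) and~\ref{lem:E}, such a piece meets the current ideal in $gA_E$ with $|E|\leq2$. All residues above the polygonal cosets making up $gA_E$ are Fano planes. For $y\in Y_g$ it follows that $R_\tau(y)\cong X(K_\tau)|_{A_E}$. To see this, choose an isomorphism on the three panels of $y$. Then extend it by Lemmas~\ref{lem:polygon} and~\ref{lem:glue}(b), first over the three planes through $y$ and then over the remaining planes. Each of these planes meets the previous part only in the two panels of its base chamber. So we can attach copies of $X(K_\tau)$ by Lemma~\ref{lem:glue}(a). This completes the induction.

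Let $Y$ be the resulting system over $W$. We make it a connected chamber system by taking the sets $\{y\}\cup\pi_s^{-1}(y)$, for $y\in Y_w$ and $s\notin D(w)$, as $s$-panels. Its residues are the sets $R_I(y)$. Those of type $\{s,t\}$ are generalized $m_{st}$-gons: for $m_{st}<\infty$ by construction, and for $m_{st}=\infty$ because every non-trivial element of $W_{\{s,t\}}$ has a single descent.

We now use a criterion of Tits (cf.\ \cite[Theorem~4.2]{Ro89}). Such a chamber system is a building if, for some chamber $c$, any two galleries of reduced type from $c$ to a common chamber have types representing the same element of $W$. In $Y$, a gallery of reduced type $(s_1,\ldots,s_k)$ from the base chamber ends in $Y_{s_1\cdots s_k}$. Thus $Y$ is a building, and it realizes the datum by (i) and (ii).
\end{proof}

\subsection*{Uniqueness}

\begin{theorem}\label{thm:unique}
Let $\Delta$ and $\Delta'$ realize the same local datum. Let $\Sigma\subseteq\Delta$ and $\Sigma'\subseteq\Delta'$ be apartments, and let $c\in\Sigma$ and $c'\in\Sigma'$. Then some isomorphism $\Delta\to\Delta'$ maps $c$ to $c'$ and $\Sigma$ to $\Sigma'$.
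\end{theorem}
\begin{proof}
We take $c$ and $c'$ as base chambers. An isomorphism over an ideal $\Omega$ is called \emph{good} if it maps $\Sigma|_\Omega$ into $\Sigma'$.

We first describe the obstruction to extending an isomorphism $\phi$ over $\Omega_n$. Let $\{s,t,u\}$ be hyperbolic and let $R\subseteq\Delta$ be a $\{t,u\}$-polygon of height $n+1$. If a panel $P$ of $R$ contains no top chamber, then the polygon in which $\epsilon(P,\cdot)$ is computed lies above a piece of level less than $n$. So $\phi$ is defined on that polygon and preserves $\epsilon(P,\cdot)$. Every non-top chamber of $R$ lies in such a panel, so $\phi$ is defined on its $s$-panel. Choose $s$-transversals $y$ of $R$ and $y'$ of $\phi(R)$ with $y'\circ\phi=\phi\circ y$ on the non-top chambers. For a cycle $Z$ of the opposition graph of $R$ we define the \emph{defect}
\[ d_s(Z):=\sum_{P\in Z}\bigl(\epsilon(P,y)+\epsilon(\phi(P),y')\bigr). \]
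By Lemma~\ref{lem:parity} it does not depend on the choice of $y$ and $y'$. Since the curvatures agree, we have
\begin{equation}\label{eq:sum}
\sum_Z d_s(Z)=\kappa_s(R)+\kappa_s(\phi(R))=0.
\end{equation}

We construct good isomorphisms over $\Omega_n$, each extending the previous one, for which all defects in height $n+1$ vanish. For $n=0$ there is nothing to do. Let $\phi$ be given over $\Omega_n$.

\emph{Step 1.} Extend $\phi$ to a good isomorphism over the missing elements of length $n+1$. Next let $(w,s)$ be a junction of level $n$, and let $R$ be a polygon whose top chambers lie above $w$. Choose $y$ and $y'$ as above. We want to change $y'$ on top chambers so that
\[ \epsilon(P,y)=\epsilon(\phi(P),y') \]
for every vertex $P$ of the opposition graph. A change at one edge affects exactly its two vertices. As $d_s(Z)=0$, these equations have two solutions on each cycle $Z$, and the two differ at every edge of $Z$. We choose a solution and extend $\phi$ above $ws$ by $y(x)\mapsto y'(\phi(x))$ for the top chambers $x$. At most one top chamber of $R$ lies in $\Sigma$. So the choice between the two solutions allows us to keep $\phi$ good.

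\emph{Step 2.} We treat the free pieces of level $n$ in turn. As in the proof of Theorem~\ref{thm:exist}, each meets the current ideal in $g\{1,s,t\}$ or, if it is a wing, in $g\{1,s,t,ts\}$. In the second case $\phi$ preserves $\epsilon$ by Step~1. By Lemmas~\ref{lem:polygon} and~\ref{lem:glue}(b), $\phi$ has a good extension over the piece.

\emph{Step 3.} We treat the affine pieces of level $n$ in turn. Each meets the current ideal in a set $gA_E$ with $|E|\leq2$. By Lemmas~\ref{lem:affine} and~\ref{lem:glue}(b), $\phi$ has a good extension over the piece. Now $\phi$ is defined over $\Omega_{n+1}$.

\emph{Step 4.} It remains to remove the defects in height $n+2$. Let $R$ be a polygon of this height above $gW_{\{t,u\}}$, and suppose $d_s(Z)\neq0$ for some $s$ and $Z$. By \eqref{eq:sum} and Lemma~\ref{lem:opp}, we have $m_{tu}=4$ and both cycles have defect $1$. Since $\{s,t,u\}$ is not of type $(3,3,4)$, we may assume $m_{st}=4$.

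Put $z:=gtu$. Then $\ell(z)=n$, $D(z)=\{u\}$ and $D(zt)=\{t\}$. Among the four chambers of $R$ above $z$, choose one outside $\Sigma$, and let $Q$ be its $\{s,t\}$-residue. Then $Q$ does not meet $\Sigma$. As $t\notin E(z)$, Lemma~\ref{lem:overlap} shows that all other pieces of level at most $n$ meet $zW_{\{s,t\}}$ within $z\{1,s,t,st\}$. By Lemma~\ref{lem:glue}(b) we may therefore precompose $\phi|_Q$ with the automorphism of Lemma~\ref{lem:opp}(c), and leave $\phi$ unchanged elsewhere. The new map is good and agrees with $\phi$ over $\Omega_n$.

Among the chambers of length at most $n+2$, this changes $\phi$ exactly on those of $Q$ above $zts$. They lie in the $s$-panels of the two chambers of $Q\cap R$ above $zt$. By Lemma~\ref{lem:opp}(b), one of these two chambers contributes to each cycle of $R$. So both defects $d_s(Z)$ become $0$. Any defect in height $n+2$ that is affected has direction $s$, and belongs to a polygon containing one of these two chambers at distance at least $2$ from its base chamber. As $D(zt)=\{t\}$ and $D(z)=\{u\}$, that polygon has type $\{t,u\}$ and hence is $R$. So we can remove the defects one at a time.

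This completes the induction. The union of the maps constructed is the required isomorphism.
\end{proof}

\begin{remark}\label{rem:extend}
For $n=0$ there are no junctions, and $E=\emptyset$ in Step~3. If we drop the requirement that the maps be good, we can therefore prescribe $\phi$ to be any pointed isomorphism on one affine residue through $c$. Together with chamber transitivity, this shows that every automorphism of an affine residue of $\Delta$ extends to $\Delta$.
\end{remark}

\begin{proof}[Proof of Theorems~\ref{thmA} and~\ref{thmB}]
By Theorems~\ref{thm:exist} and~\ref{thm:unique}, each local datum is realized by exactly one building up to isomorphism, and this building is strongly transitive. The building determines the datum, since the projective plane at infinity of $X(K)$ determines $K$.

Conversely, let $\Delta$ be strongly transitive. Residues of equal type are permuted transitively, so they are isomorphic and have the same curvatures. An affine residue $X$ is strongly transitive, so $\Aut(X)$ is chamber-transitive and non-discrete. By a theorem of Radu \cite[Theorem~A]{Ra19}, which builds on work of Van Maldeghem and Van Steen, a locally finite thick $\widetilde A_2$-building with these properties is the Bruhat--Tits building of $\mathrm{PGL}_3(D)$. Here $D$ is a finite-dimensional division algebra over a local field. If $D$ has degree $d$ over its center, then its residue field has degree $d$ over that of the center. In our case the residue field is $\FF_2$, so $D$ is commutative. Thus $\Delta$ realizes a local datum.
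\end{proof}

\section{Twinnings and simple groups}\label{sec:appl}

\subsection*{Twin buildings}

Let $E_2(c)$ denote the union of the residues of rank $2$ through $c$. We use the main result of \cite{BCM}. It concerns two thick twin buildings of the same $2$-spherical type, with pairs of opposite chambers $(c_+,c_-)$ and $(c_+',c_-')$. It implies that every isometry $E_2(c_+)\cup\{c_-\}\to E_2(c_+')\cup\{c_-'\}$ extends to an isomorphism between the positive halves.

\begin{lemma}\label{lem:twin}
Two trivalent twin buildings whose common type is an affine or hyperbolic triple have isomorphic positive halves.
\end{lemma}
\begin{proof}
Choose opposite pairs as above. For $|J|=2$ let $R_J$ be the $J$-residue of $c_+$, and put $d_J:=\proj_{R_J}c_-$. This chamber is opposite to $c_+$ in $R_J$, and $\delta_*(c_-,x)=r_J\delta(d_J,x)$ for $x\in R_J$. Define $R_J'$ and $d_J'$ likewise, and let $\phi_J\colon R_J\to R_J'$ be the isomorphism mapping $(c_+,d_J)$ to $(c_+',d_J')$.

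On a panel $P$ through $c_+$, these maps agree at $c_+$ and at $\proj_Pc_-$, and hence on all of $P$. So they combine to a bijection $E_2(c_+)\to E_2(c_+')$ preserving the codistance from $c_-$. If $R_J\cap R_{J'}=P$, $x\in R_J$ and $x'\in R_{J'}$, then $\delta(x,x')=\delta(x,p)\delta(p,x')$ with $p=\proj_Px$. Thus the bijection is an isometry, and \cite{BCM} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $\Delta_0$ be the positive building of a split Kac--Moody group over $\FF_2$ with Weyl group $(W,S)$. In a twin building, a residue and an opposite residue form a twin building. Moreover, $X(\Laurent)$ is a half of the twin building of $\mathrm{SL}_3(\FF_2[T,T^{-1}])$. By Lemma~\ref{lem:twin}, all affine residues of $\Delta_0$ are therefore isomorphic to $X(\Laurent)$.

Let $\{s,t,u\}$ be hyperbolic and let $R$ be the $\{t,u\}$-residue of the fundamental chamber $c$. The group $L:=\langle U_{\pm\alpha_t},U_{\pm\alpha_u}\rangle$ is transitive on $R$. Since the torus is trivial, the stabilizer $L_c$ is generated by the positive root groups of $L$, and these fix $sc$. So $y(gc):=gsc$ $(g\in L)$ defines an $L$-equivariant $s$-transversal of $R$.

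Let $P$ be the $t$-panel of $c$, and let $P^*$ be the panel opposite to $P$ in the fundamental apartment of the $\{s,t\}$-residue of $c$. The line determined by $y(c)$ passes through the point $P^*$ if $m_{st}=3$, and meets the line $P^*$ if $m_{st}=4$. The group $\langle U_{\pm\alpha_t}\rangle$ is transitive on $P$ and stabilizes $P^*$. Hence $\epsilon(P,y)=0$. The same holds for the $u$-panel of $c$, and by equivariance for all panels of $R$. So all curvatures of $\Delta_0$ vanish.

Thus $\Delta_0$ realizes the datum in the statement. By Theorem~\ref{thm:unique} it is the only building that does so. By Lemma~\ref{lem:twin}, every trivalent half of a twin building of type $(W,S)$ has the same affine and hyperbolic residues as $\Delta_0$. So it realizes the same datum.
\end{proof}

\subsection*{Simple groups}

We give $\Aut(\Delta)$ the topology of pointwise convergence. Chamber stabilizers are compact and open. They are pro-$2$ groups, because the maps $\pi_s$ are two-to-one. Simple cocompact normal subgroups in groups with a BN-pair were obtained by Caprace and Monod (cf.\ \cite[Corollary~3.1]{CM11}). We include an argument that also gives strong transitivity.

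\begin{lemma}\label{lem:normal}
Let $H\leq\Aut(\Delta)$ be closed and strongly transitive. Then every non-trivial closed normal subgroup $N$ of $H$ is strongly transitive, and there is a smallest such subgroup.
\end{lemma}
\begin{proof}
As $\Delta$ is thick and irreducible, $N$ is chamber-transitive (cf.\ \cite[Lemma~6.61]{AB08}). So $H/N$ is profinite. Let $\alpha$ be a root of an apartment $\Sigma$, and write $\Fix$ for pointwise stabilizers in $H$. By the computation in Lemma~\ref{lem:ends}, the reflection of $\alpha$ lies in an infinite dihedral reflection subgroup. Hence $\alpha$ contains an infinite strictly decreasing chain of roots. It therefore contains arbitrarily large balls, and so a translate of each finite subset of $\Sigma$.

Let $O$ be an open normal subgroup of $H$ containing $N$. By compactness, some finite $\Theta\subseteq\Sigma$ satisfies $\Fix(\Theta)\subseteq O\Fix(\Sigma)$. The right-hand side is normalized by the stabilizer of $\Sigma$, so we may assume $\Theta\subseteq\alpha$. Intersecting over all $O$ gives $\Fix(\alpha)\subseteq N\Fix(\Sigma)$. Thus $N\cap\Fix(\alpha)$ is transitive on the apartments containing $\alpha$.

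Now let $\Sigma\neq\Sigma'$ be apartments through a chamber $c$. Choose $x\in\Sigma\setminus\Sigma'$ closest to $c$, and a neighbor $x'\in\Sigma\cap\Sigma'$ of $x$ which is closer to $c$. Let $\alpha$ be the root of $\Sigma$ containing $x'$ but not $x$. Then $\Sigma\cap\Sigma'\subseteq\alpha$ by convexity, and some element of $N\cap\Fix(\alpha)$ maps $x$ into $\Sigma'$. Repeating this, we find elements of $N_c$ mapping arbitrarily large balls of $\Sigma$ around $c$ into $\Sigma'$. As $N_c$ is compact, one of its elements maps $\Sigma$ to $\Sigma'$. So $N$ is strongly transitive.

If two such subgroups $N,N'$ intersected trivially, they would commute, and $N_c$ would fix all of $N'c=\Delta$. This is impossible. So these subgroups form a family closed under finite intersections. By compactness, the intersection of the whole family is chamber-transitive, and hence non-trivial.
\end{proof}

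\begin{proof}[Proof of Theorem~\ref{thmD}]
By Lemma~\ref{lem:normal}, $M$ exists and is strongly transitive. So it is non-discrete, and it is generated by the compact stabilizers of the panels of one chamber. By the same lemma, $M$ has a smallest non-trivial closed normal subgroup. That subgroup is normal in $\Aut(\Delta)$ and hence equals $M$. Thus $M$ is topologically simple.

Let $X$ be a residue of affine type $\tau$. By Remark~\ref{rem:extend}, the stabilizer $M_X$ induces a chamber-transitive normal subgroup of $\Aut(X)\leq\mathrm{P\Gamma L}_3(K_\tau)$. It cannot commute with the strongly transitive simple normal subgroup $\mathrm{PSL}_3(K_\tau)$. So it contains this subgroup.

Finally, a compact subgroup of $M$ fixes a point of the Davis realization and so stabilizes a spherical residue (cf.\ \cite[Chapter~12]{AB08}). Such a residue has $1$, $3$, $21$ or $45$ chambers. Hence every pro-$2$ subgroup of $M$ fixes a chamber. As $M_c$ fixes no chamber other than $c$, the chambers correspond bijectively to the maximal pro-$2$ subgroups of $M$. The minimal subgroups properly containing $M_c$ are the stabilizers of the panels of $c$, and their conjugacy classes correspond to the elements of $S$. This recovers $\Delta$ up to a permutation of $S$.
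\end{proof}

\end{document}
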